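\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Short geodesics of prescribed index on a Riemannian 2-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a Riemannian $2$-sphere of diameter $d$. We prove that $M$ carries a simple periodic geodesic of positive index and length $\leq 120d$. This disproves a conjecture of Y.~Liokumovich, A.~Nabutovsky and R.~Rotman. For a generic metric we find simple periodic geodesics of indices $1$, $2$ and $3$ of length $\leq 180d$. Any two non-conjugate points are connected, for every $k$, by a geodesic of index $k$ and length $\leq (25k+1)d$.

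We also prove that $M$ can be swept out by based loops of length $\leq 12d(1+hd)$, where $h$ is the topological entropy of the geodesic flow. A similar estimate in terms of the total curvature is optimal up to a constant factor.
\end{abstract}

\maketitle

\section{Main results}

Consider a $2$-sphere $M$ with a smooth Riemannian metric of diameter $d$. If the metric is generic, then $M$ has simple periodic geodesics of indices $1$, $2$ and $3$ (\cite{DMMS}, \cite{Ko}). By Morse theory, two non-conjugate points of $M$ are connected by geodesics of every index. Can such geodesics be found with lengths majorized in terms of $d$?

The usual minimax procedure does not find them. Using an idea of S.~Frankel and M.~Katz \cite{FK}, Y.~Liokumovich \cite{L} constructed spheres of diameter $1$ on which every sweep-out contains a very long curve. The known estimates in terms of $d$ get around this by giving up the index. A.~Nabutovsky and R.~Rotman connected any two points by $k$ geodesics of length $\leq 22kd$ (\cite{NR2}), and together with Liokumovich they found three simple periodic geodesics of length $\leq 20d$ (\cite{LNR2}). The geodesics in both theorems may all be local minima of the length. For positive indices these authors obtained a bound of order $d\ln(Area(M)/d^2)$ (\cite{LNR}, \cite{LNR2}). At the end of \cite{LNR} they conjectured that the diameter alone does not control the length of the shortest simple periodic geodesic of positive index.

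We prove that it does. Let us say that a geodesic $\gamma$ has \emph{type $k$} if
$$ind(\gamma)\leq k\leq ind(\gamma)+nul(\gamma).$$
Here $ind$ and $nul$ count the negative and the zero eigenvalues of $-\frac{d^2}{ds^2}-K$, where $K$ is the Gaussian curvature. The boundary conditions are periodic for a periodic geodesic and Dirichlet for a segment. The type of a non-degenerate geodesic is its index.

\medskip\noindent
{\bf Main Theorem A.} {\it For $k=1,2,3$ every Riemannian $2$-sphere of diameter $d$ has a simple periodic geodesic of type $k$ and length $\leq 60kd$. In particular, it has a simple periodic geodesic of positive index and length $\leq 120d$.}

\medskip
The second assertion follows from the case $k=2$, as the lowest eigenvalue is simple. The first one fails for $k\geq 4$, as the round sphere shows. For geodesics between two points there is no restriction on $k$.

\medskip\noindent
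{\bf Main Theorem B.} {\it For all $p,q\in M$ and every $k\geq 0$ there is a geodesic from $p$ to $q$ of type $k$ and length $\leq (25k+1)d$.}

\medskip
The round sphere shows that the linear dependence on $k$ is necessary. No such theorem holds in dimension three. Indeed, $S^3$ has metrics of diameter $1$ and curvature $\leq\epsilon$ (\cite{BG}), and for them a geodesic shorter than $\pi/\sqrt\epsilon$ has no conjugate points.

Both theorems come from a description of the spheres that have no short sweep-outs. Following \cite{LNR}, let $Bdias_p(M)$ be the infimum of all $L$ such that $M$ can be swept out by loops based at $p$ of length $\leq L$, and let $Bdias(M)=\sup_p Bdias_p(M)$. It turns out that the longer the sweep-outs are, the more short unstable geodesics there must be.

\begin{theorem}\label{many}
Let $j\geq 2$ be an integer, and assume that $Bdias(M)>(6+2j)d$. Then for each $k=1,\ldots,2^j-1$ there is a simple periodic geodesic on $M$ of type $k$ and length $\leq 60kd$.
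\end{theorem}

The same description gives two analogs of Main Theorem B of \cite{LNR} that do not involve the area. Let $h$ be the topological entropy of the unit speed geodesic flow, and let $K_+=\max\{K,0\}$.

\medskip\noindent
{\bf Main Theorem C.} {\it Every Riemannian $2$-sphere satisfies}
\begin{align}
Bdias(M)&\leq 12d\,(1+hd),\label{entropy}\\
Bdias(M)&\leq 8d+2d\log_2\Bigl(1+\frac1{2\pi}\int_M K_+\Bigr).\label{curvature}
\end{align}

So the phenomenon of Frankel and Katz cannot occur when the entropy vanishes. The estimate \eqref{curvature} is optimal up to a constant factor. The spheres in the first part of \cite[Theorem BB]{LNR} are glued from $O(3^n)$ flat triangles, so they can be smoothed with $\int K_+=O(3^n)$, while their diastoles exceed $const\cdot nd$.

We did not try to optimize the constants. Our methods are two-dimensional. They do not answer M.~Gromov's question of whether the diameter bounds the length of the shortest periodic geodesic in higher dimensions.

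Here is the plan of the proof. In section 2 we try to construct a short sweep-out by moving along the cut locus of $p$, as in \cite{NR1}. At each vertex we first contract the cheaper of two loops. This device also gives the logarithmic estimates for the filling length in group theory (cf.\ \cite{GR}). If the attempt fails, we find many disjoint convex digons, and hence many disjoint discs bounded by short stable geodesics. (For the principle that long homotopies force local minima of the length see \cite{Cr}, \cite{N}.) A second application of the same argument shows that an innermost such disc can be contracted through short loops. We call these discs caps.

In earlier work the stable geodesics were the final product. Here they serve as barriers: a curve that misses a cap continues to miss it while being shortened. Now take a short curve that visits $k$ caps, and pull it over each of them independently. We get a $k$-dimensional cube of short curves, and every curve on the boundary of the cube skips a visit. This cube is a non-trivial cycle modulo the curves that skip a visit. Its minimax is a geodesic of index $k$. The idea of doing Morse theory relative to known geodesics is due to S.~Angenent \cite{An}.

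Section 3 contains the proof of Theorem C, and section 4 the relative minimax lemma. We prove Theorem B in section 5. For Theorem A all curves in the cube must be simple. Section 6 derives the necessary tool from the monotonicity theorem of \cite{CCMOR}, and section 7 completes the proofs of Theorem A and Theorem \ref{many}.

\section{Sectors of the cut locus and caps}

We begin with a reduction. Fix a length much greater than all the bounds to be proved. Call a metric \emph{generic} if it is analytic and all periodic geodesics below this length are non-degenerate. There are then finitely many of them. Generic metrics are $C^\infty$-dense (\cite{Ano}), and it suffices to prove our theorems for them.

Indeed, $d$, $Bdias$ and $\int K_+$ depend continuously on the metric, and $h$ is upper semicontinuous in the $C^\infty$ topology (\cite{Y}, \cite{Ne}). A limit of geodesics of type $k$ has type $k$. Finally, a periodic geodesic on $S^2$ that is a $C^1$-limit of simple closed curves is simple, since it has no transverse self-intersections and cannot be a multiple of a two-sided curve. In Theorem B we may likewise assume that $p$ and $q$ are distinct and non-conjugate. From now on the metric is generic.

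\begin{definition}
A \emph{stable disc} is a closed disc in $M$ bounded by a simple non-degenerate periodic geodesic of index $0$. A \emph{cap} is a stable disc $D$ such that $|\partial D|\leq 4d$ and $\partial D$ can be contracted in $D$ through loops of length $<19d$ based at a point of $\partial D$.
\end{definition}

We will treat two kinds of discs $D$ at once:

\smallskip
(a) $D=\hat M$ is obtained from $M$ by replacing a point $p$ with its circle of directions. Lengths are measured in $M$, so that $|\partial D|=0$.

(b) $D$ is a stable disc with $|\partial D|\leq 4d$.

\smallskip\noindent
All homotopies below consist of paths that are uniformly Lipschitz with respect to a smooth metric on the closed disc.

For $u\in\partial D$ let $\sigma_u$ be the inner normal geodesic from $u$ to its cut point $c(u)$. These segments cover $D$, have length $\leq d$, and meet only at their cut points. As the metric is analytic, the cut locus is a point or a finite tree, and in the second case $c$ goes around the tree, traversing each edge twice (\cite{My}, \cite{Fi}).

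An arc $I=[u,v]\subset\partial D$ with $c(u)=c(v)$ will be called a \emph{sector} with \emph{apex} $c(u)$. We allow $I$ to be a point or the whole circle. Put
$$U_I=\bigcup_{w\in I}\sigma_w,\qquad \chi_I=\sigma_u*\bar\sigma_v,$$
where the bar reverses a path. Except in the two extreme cases, $U_I$ is a disc bounded by $I$ and $\chi_I$. In case (a) its image in $M$ is a geodesic digon with a vertex at $p$. In case (b) it is a geodesic triangle with right angles at $u$ and $v$. We call $I$ \emph{convex} if all angles of this polygon are $\leq\pi$ and at least one is $<\pi$.

Let $e(I)$ be the infimum of all $E$ such that $\chi_I$ is path homotopic to $I$ in $U_I$ through paths of length $\leq |I|+E$.

\begin{lemma}\label{rules}
A. If $I$ is a point, then $e(I)\leq 2d$.

B. If $I$ shrinks to $J$ through a continuous nested family of sectors, then $e(I)\leq\max\{2d,e(J)\}$.

C. If $I$ is the union of adjacent sectors $I_1,I_2$ with the same apex and $e(I_1)\leq e(I_2)$, then $e(I)\leq\max\{4d,\ e(I_1)+2d,\ e(I_2)\}$.

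D. If $I$ is convex and $e(I)>3|I|+4d$, then the interior of $U_I$ contains a stable disc with boundary of length $\leq |I|+2d$.
\end{lemma}

\begin{proof}
A. Retract $\sigma_u*\bar\sigma_u$ along itself.

B. Use the paths $\chi_{I'}$ of the intermediate sectors $I'$, extended by the two arcs of $I\setminus I'$. Then apply the homotopy for $J$.

C. Let $w$ be the common endpoint. Growing a doubled copy of $\sigma_w$ from the apex, we pass from $\chi_I$ to the join of $\chi_{I_1}$ and $\chi_{I_2}$ through paths of length $\leq 4d$. Move $\chi_{I_1}$ to $I_1$ while keeping $\chi_{I_2}$ fixed. Then move $\chi_{I_2}$ to $I_2$.

D. Round the corners of $U_I$ in very small neighborhoods. We get a smooth simple curve $c_0$ of length $\leq |I|+2d$ whose geodesic curvature $\kappa$ is non-negative and not identically zero. Apply the curve shortening flow. Since $\kappa_t=\kappa_{ss}+\kappa^3+K\kappa$, we have $\kappa>0$ for $t>0$, and the curves $c_t$ move strictly inwards. By Grayson's theorem \cite{Gra} they shrink to a point or accumulate on a simple periodic geodesic $\nu$.

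In the second case $\nu$ has index $0$. Otherwise, push $\nu$ slightly outwards along the first eigenfunction. The curvature vector of the resulting curve points away from $\nu$, and by the maximum principle $c_t$ could never reach this curve. Thus $\nu$ bounds the required disc.

Suppose that the curves shrink to a point $o$. Then they foliate the punctured disc inside $c_0$, and we can use a construction of G.~Chambers and R.~Rotman \cite{CR}. Connect a point of $c_0$ near $u$ with $o$ by a path $\beta$ inside $c_0$ of length $\leq |I|+d+\epsilon$, following $I$ and one of the segments $\sigma_w$. For each $s$ consider the loop that runs along $\beta$ to $\beta(s)$, goes around the leaf through $\beta(s)$, and returns along $\beta$. These loops connect $c_0$ with $\beta*\bar\beta$, which retracts along itself. Hence $\chi_I*\bar I$ contracts in $U_I$ through loops based at $u$ of length $\leq 3|I|+4d+O(\epsilon)$. Passing from $\chi_I$ to $\chi_I*\bar I*I$ and then to $I$, we get $e(I)\leq 3|I|+4d$, a contradiction.
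\end{proof}

Let $I_0$ be the whole circle, with its endpoint chosen so that the apex is a leaf of the cut locus. Move the apex away from this leaf along the edges, and at each vertex split the sector repeatedly into two. This gives a finite rooted tree of sectors with root $I_0$. Each of its nodes is a point as in A, has one child as in B, or has two children as in C. (If the cut locus is a point, then $I_0$ shrinks to a point as in B.)

\begin{lemma}\label{branch}
Let $E\geq 4d$ and $j\geq 0$. If a node $I$ satisfies $e(I)>E+2(j+1)d$, then $I$ contains $2^j$ sectors $J$ with disjoint interiors such that $e(J)>E$ and the angle of $U_J$ at the apex is $\leq\pi$.
\end{lemma}

\begin{proof}
Descend from $I$ to a node that satisfies the same inequality while none of its children do. By parts A and B of Lemma \ref{rules} it has two children, and by part C both of them have $e>E+2jd$. If $j\geq 1$, apply induction to each child. If $j=0$, note that the angles of the children at their common apex add up to at most $2\pi$, and take the child with the smaller angle.
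\end{proof}

\begin{lemma}\label{cap}
Every stable disc with boundary of length $\leq 4d$ contains a cap.
\end{lemma}

\begin{proof}
Among the stable subdiscs with boundary of length $\leq 4d$ choose one, $D$, that is minimal with respect to inclusion. Suppose that $e(I_0)>14d$ for $D$. Lemma \ref{branch} with $E=10d$ and $j=1$ gives two convex sectors with disjoint interiors and with $e>10d$. One of them has length $\leq 2d$. By Lemma \ref{rules} D there is a smaller stable disc with boundary of length $\leq 4d$, which is impossible. So $e(I_0)\leq 14d$, and $\partial D$ contracts through based loops of length $\leq 18d+\epsilon$.
\end{proof}

In case (a) put $b_p=\max\{2d,e(I_0)\}$. The boundary of $\hat M$ contracts in $\hat M$ through based loops of length $\leq b_p+\epsilon$. The projection of this contraction to $M$ is a sweep-out, so that
$$Bdias_p(M)\leq b_p.$$

\begin{proposition}\label{flower}
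Assume that $j\geq 2$ and $b_p>(6+2j)d$. Then there are $N=2^j-1$ digons $U_1,\ldots,U_N$ of the form $U_I$ with disjoint interiors, such that the interior of each $U_i$ contains a stable disc $G_i$ with $|\partial G_i|\leq 2d$ and a cap $D_i\subset G_i$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{branch} with $E=4d$. We get $2^j\geq 4$ digons, and at most one of them has an angle $\geq\pi$ at $p$. Apply Lemma \ref{rules} D and Lemma \ref{cap} to the others.
\end{proof}

Note that a minimizing geodesic issuing from $p$ meets the interior of at most one $U_i$. In particular, the shortest paths from $p$ to the discs $G_i$ (or $D_i$) meet only at $p$, and each of them misses the other discs. We call these paths \emph{stems}. Their lengths do not exceed $d$.

\section{Proof of Theorem C}

By the Gauss--Bonnet theorem $\int_{G_i}K=2\pi$. Put $m=\frac1{2\pi}\int K_+\geq 2$ and $j=\lfloor\log_2(m+1)\rfloor+1$. Then $j\geq 2$ and $2^j-1>m$, so the conclusion of Proposition \ref{flower} cannot hold. Hence $b_p\leq(6+2j)d$ for every $p$, and \eqref{curvature} follows.

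Now assume that $b_p>(6+2j)d$ for some $j\geq 3$. Let $\Omega$ be the complement of the interiors of $G_1,\ldots,G_N$. Consider the loops that run along a stem, around $\partial G_i$, and back. They have length $\leq 4d$, and $N-1$ of them freely generate $\pi_1(\Omega,p)$. So for each $n$ at least $(2N-3)^n$ classes contain loops of length $\leq 4nd$. Since $\partial\Omega$ is geodesic, a shortest loop in each class is a geodesic of $M$.

Fix $\rho>0$ so small that any two points of $\Omega$ at distance $\leq 10\rho$ are connected by a unique minimizing geodesic, and this geodesic lies in $\Omega$. At least $(2N-3)^n\rho/(4nd+\rho)$ of our geodesic loops have lengths in one interval of length $\rho$. Two of these geodesics cannot stay $\rho$-close during the time $4nd$, since the loops would then be homotopic in $\Omega$. Therefore
$$4dh\geq\ln(2N-3)=\ln(2^{j+1}-5)\geq j\ln 2,$$
and so $j\leq 6hd$. Taking $j=\lfloor 6hd\rfloor+3$ we conclude that $b_p\leq(6+2j)d\leq 12d(1+hd)$. \qed

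\section{A relative minimax lemma}

All homology groups have coefficients in $\mathbb Z_2$. For a space $X$ with a function $f$ we write $X^{<a}=\{f<a\}$. Fix a bound $b$. We will use two pairs $(X,f)$.

\medskip\noindent
{\bf Broken geodesics.} Take a large $m$. Let $X$ consist of the broken geodesics with vertices $x_0=p,x_1,\ldots,x_m=q$ for which
$$f=\Bigl(m\sum_i dist(x_i,x_{i+1})^2\Bigr)^{1/2}<b.$$
Their segments are shorter than $b/\sqrt m$. The critical points of $f$ are the geodesics from $p$ to $q$ of length $<b$. They are non-degenerate, have their usual indices, and the value of $f$ on them is the length (\cite[\S 16]{Mi}).

By the \emph{shortening} we mean the deformation that moves $x_1,\ldots,x_{m-1}$, one after another, along a short geodesic to the midpoint of its two neighbors. It does not increase $f$, because the squared distance is convex in small balls. It fixes the critical points and strictly decreases $f$ at all other points.

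\medskip\noindent
{\bf Simple closed curves.} Let $X$ be the space of smooth embedded non-parametrized closed curves of length $f<b$, with the $C^\infty$ topology. The critical points are the simple periodic geodesics. The \emph{shortening} is the curve shortening flow, slowed down on very short curves as in \cite[Theorem 1.2]{DMMS}.

\medskip
In both cases there are finitely many critical points, and the following two properties hold for $0<c<b$.

\smallskip
(i) For every neighborhood $V$ of the critical points at the level $c$ there is $\epsilon>0$ such that the shortening takes each compact subset of $X^{<c+\epsilon}$ into $X^{<c-\epsilon}\cup V$.

(ii) A critical point of index $l$ at the level $c$ has arbitrarily small open neighborhoods $V$ with $H_k(V,V^{<c})=0$ for $k\neq l$. (For closed curves, ``neighborhood'' in (i) and (ii) refers to the $C^1$ topology.)

\smallskip
For broken geodesics (i) follows from compactness and (ii) from the Morse lemma. For closed curves, \cite[Theorem 1.2 (iv)]{DMMS} asserts (i) with $V$ replaced by the set of curves that have length in $(c-\delta^2,c+\delta^2)$ and satisfy $|\kappa|<\delta$, for any $\delta>0$. For small $\delta$ this set lies in the given $V$.

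To check (ii), write the nearby curves as normal graphs of functions $u=u_-+u_+$, split according to the negative and positive spaces of the second variation. Let $V$ be given by $\|u_\pm\|_{C^1}<\delta$. For small $\delta$ the length is convex in $u_+$ on $V$. Also, $f(u_+)\geq c$, and $f(u_-)<c$ for $u_-\neq 0$. Hence $u_-+su_+$, $s\in[0,1]$, deforms $(V,V^{<c})$ onto $(B^l,B^l\setminus\{0\})$.

\begin{lemma}\label{minimax}
Let $Y\subset X$ be an open set invariant under the shortening. Assume that no critical point outside $Y$ is a $C^1$-limit of curves from $Y$, and that $\inf_{X\setminus Y}f>0$. If $H_k(X,Y)\neq 0$, then $X\setminus Y$ contains a critical point of index $k$.
\end{lemma}

\begin{proof}
Take a non-zero class, and let $c$ be the infimum of all $a$ such that it is represented by a relative cycle in $X^{<a}$. Then $0<c<b$. Suppose that no critical point at the level $c$ outside $Y$ has index $k$. Choose neighborhoods of the critical points at the level $c$ outside $Y$ as in (ii), disjoint from each other and from $Y$, and let $V$ be their union.

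In our applications $Y$ is open in the $C^1$ topology, and this is how we understand the hypothesis. So (i) applies to $V\cup Y$, and our class is represented in $(X^{<c}\cup V\cup Y,Y)$. By excision
$$H_k(X^{<c}\cup V\cup Y,\ X^{<c}\cup Y)=H_k(V,V^{<c})=0.$$
Therefore the class comes from $H_k(X^{<c}\cup Y,Y)=H_k(X^{<c},X^{<c}\cap Y)$. Cycles have compact supports, so it is represented in $X^{<a}$ for some $a<c$. This contradicts the definition of $c$.
\end{proof}

The sets $Y$ will be defined by means of the caps. Push the boundary of a cap $D$ slightly inwards along the first eigenfunction. The new curve bounds a closed disc $D'$ in the interior of $D$, which we call the \emph{core} of $D$. Since $\partial D$ is strictly stable, the curvature vector of $\partial D'$ points out of $D'$. In other words, the complement of the core is locally strictly convex. Consequently:

\smallskip
(C1) A sufficiently short geodesic segment with endpoints outside $D'$ misses $D'$.

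(C2) If a periodic geodesic, or a geodesic with endpoints outside $D'$, meets $D'$, then it meets the interior of $D'$.

(C3) A simple closed curve that misses $D'$ continues to miss it under the curve shortening flow.

\section{Proof of Theorem B}

Let $k\geq 1$, let $\sigma$ be a minimizing geodesic from $p$ to $q$, and let $X$ be the space of broken geodesics with $b=(25k+1)d$. We move compact families of paths of length $<b$ into $X$ in the usual way, by inscribing broken geodesics with a large $m$.

\smallskip
\textbf{Case 1.} $b_p\leq 10d$. A sweep-out by loops at $p$ represents the generator $x$ of the Pontryagin ring $H_*(\Omega_pM)=\mathbb Z_2[x]$. The joins of $k$ loops of a short sweep-out with $\sigma$ form a $k$-cycle that represents $x^k\neq 0$ and consists of paths of length $<(11k+1)d$. Apply Lemma \ref{minimax} with $Y=\emptyset$.

\smallskip
\textbf{Case 2.} $b_p>10d$. Proposition \ref{flower} gives three caps. The path $\sigma$ misses at least two of them, say $D_1$ and $D_2$. Let $(i_1,\ldots,i_k)=(1,2,1,2,\ldots)$. Say that a path $\gamma$ \emph{makes all visits} if there are $t_1<\cdots<t_k$ with $\gamma(t_l)\in D'_{i_l}$ for all $l$. The cores are closed and disjoint, so this is a closed condition. Let $Y$ be the set of paths in $X$ that do not make all visits.

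We claim that $Y$ is invariant under the shortening if $m$ is large. By (C1), a broken geodesic makes all visits if and only if it makes them at its vertices. Suppose that a vertex $x_i$ lies in a core at some moment of its motion. By (C1), one of $x_{i-1},x_i,x_{i+1}$ was in this core before the motion. Consecutive visits are to different cores, and so are many vertices apart. Hence if the new path makes all visits, then so did the old one. This proves the claim.

By (C2), a geodesic that makes all visits makes them to the interiors of the cores, and then so do all nearby paths. Thus $Y$ satisfies the assumptions of Lemma \ref{minimax}. It remains to show that $H_k(X,Y)\neq 0$.

Choose points $y_1,y_2$ in the interiors of $D'_1,D'_2$, and put $y=(y_{i_1},\ldots,y_{i_k})$. Let $\Delta=\{0\leq t_1\leq\cdots\leq t_k\leq 1\}$, and consider the map
$$X\times\Delta\longrightarrow M^k,\qquad (\gamma,t)\longmapsto(\gamma(t_1),\ldots,\gamma(t_k)).$$
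It omits $y$ on $Y\times\Delta$. It also omits $y$ on $X\times\partial\Delta$, because consecutive entries of $y$ are distinct and differ from $p$ and $q$. Taking the product with the fundamental class of $(\Delta,\partial\Delta)$, we obtain a homomorphism
$$\theta:H_k(X,Y)\longrightarrow H_{2k}(M^k,M^k\setminus\{y\})=\mathbb Z_2.$$
(This is a mod $2$ version of K.-T.~Chen's iterated integral.)

For $i=1,2$ connect $p$ with the base point of the contraction of $\partial D_i$ along the stem and an arc of $\partial D_i$. This path has length $\leq 3d$. Conjugate the contraction by this path, and at the end retract the doubled path. We obtain loops $\omega_i(s)$, $s\in[0,1]$, of length $<25d$ based at $p$. They all miss the other cap, and $\omega_i(0)$ and $\omega_i(1)$ miss both cores. The map $(s,t)\mapsto\omega_i(s)(t)$ has degree $1$ modulo $2$ over $y_i$. Consider the cube of paths
$$\omega_{i_1}(s_1)*\cdots*\omega_{i_k}(s_k)*\sigma,\qquad s\in[0,1]^k.$$
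Their lengths are less than $b$. On the boundary of the cube one of the $k$ loops misses both cores, and each of the others meets at most one core. Such a path cannot make $k$ alternating visits. So the cube is a relative cycle of $(X,Y)$.

For the same reason, if a path of the cube passes through $y_{i_1},\ldots,y_{i_k}$ in this order, then the $l$th passage occurs in the $l$th loop. Hence the value of $\theta$ on the cube is the product of the $k$ degrees, which equals $1$. \qed

\section{Covering a disc by disjoint short arcs}

We will use the following theorem of E.~Chambers, G.~Chambers, A.~de Mesmay, T.~Ophelders and R.~Rotman (\cite{CCMOR}, Theorem 1.2 and the paragraph after it). \emph{If the boundary circles of a Riemannian annulus are homotopic through curves of length $<L$, then they are monotonically homotopic through curves of length $<L$.} After a small perturbation a monotone homotopy becomes a diffeomorphism from $S^1\times[0,1]$ onto the annulus. We need a version for based loops (cf.\ \cite[\S 8]{LNR}).

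\begin{lemma}\label{rectangle}
Let $D\subset M$ be a smooth disc whose boundary contracts in $D$ through loops of length $\leq L$ based at $x\in\partial D$. For each $\epsilon>0$ there is a smooth embedding $F$ of $[0,1]^2$ into the $\epsilon$-neighborhood of $D$ such that its image contains $D$, the arcs $F([0,1]\times\{t\})$ have length $<L+\epsilon$, and the two vertical sides have length $<\epsilon$.
\end{lemma}

\begin{proof}
Choose $\delta\ll\eta\ll\epsilon\leq 1$, and let $R=10(L+1)$. Attach a flat band $[0,R]\times[0,\delta]$ to $\partial D$ along two arcs of length $\delta$ that lie on either side of $x$ at distance $\eta/10$ from it. After smoothing we get an annulus $A$. The given contraction shows that its boundary circles are homotopic through curves of length $<R+L+\epsilon/2$. Hence there is a diffeomorphism $\Phi:S^1\times[0,1]\to A$ such that the circles $c_t=\Phi(\cdot,t)$ satisfy the same bound. Each $c_t$ crosses the band from end to end.

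Let $Z=(R/3,2R/3)\times[0,\delta]$. Exactly one component $J_t$ of $c_t^{-1}(Z)$ reaches the middle segment $\{R/2\}\times[0,\delta]$, since two such components would give $|c_t|\geq 4R/3$. This component crosses $Z$ from one end to the other. It follows that $\{(s,t):s\in J_t\}$ is open. Its fibers are intervals, so a partition of unity gives a smooth function $s(t)\in J_t$.

Remove from $S^1\times[0,1]$ a narrow strip around the graph of $s$. The restriction of $\Phi$ to the rest is an embedded rectangle in $A$. It contains $D$, its horizontal arcs lie in the circles $c_t$, and its vertical sides lie in $Z$.

Finally, embed $A$ into $M$. Use the identity on $D$, and lay the band along an arc outside $D$ of length $\leq\eta$. The two end pieces of length $\eta$ are tapered, and the remaining part of the band is shrunk in both directions. Since $\delta\ll\eta$, this map can be chosen with a Lipschitz constant as close to $1$ as we wish. On the remaining part it is $\lambda$-Lipschitz, where $\lambda>0$ is chosen after $\Phi$ and $s$. The portion of $c_t$ outside this part has length $<L+\epsilon/2+2\eta$. For a small $\lambda$ we obtain the required estimates.
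\end{proof}

\section{Proofs of Theorem A and Theorem \ref{many}}

Let $X$ be the space of simple closed curves of length $<b=60kd$. Fix a very small $\rho>0$, and put $Y_0=X^{<\rho}$. Let $\tilde X\to X$ be the double cover whose points are pairs of a curve and one of the two discs that it bounds. Over $Y_0$ this cover has a section that picks the large disc. Recall that a double cover of $X$ with a section over a subset $Y$ determines a class in $H^1(X,Y)$.

Both theorems follow from the two cases below. For Theorem \ref{many} choose $p$ with $b_p>(6+2j)d$ and use Case 1. For Theorem A take any $p$, and use Case 1 with $j=2$ or Case 2.

\smallskip
\textbf{Case 1.} $b_p>(6+2j)d$, where $j\geq 2$ and $k\leq 2^j-1$. Take the caps $D_1,\ldots,D_k$ from Proposition \ref{flower}, and define
$$Y_i=Y_0\cup\{\gamma\in X:\gamma\cap D'_i=\emptyset\},\qquad Y=Y_1\cup\cdots\cup Y_k.$$
By (C2) and (C3) the set $Y$ satisfies the assumptions of Lemma \ref{minimax}. Extend our section to $Y_i$ by picking the disc that contains $D'_i$. The two rules agree where both apply, since $\rho$ is small. We obtain classes $w_i\in H^1(X,Y_i)$. We will show that
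$$w_1\cup\cdots\cup w_k\neq 0\quad\text{in }H^k(X,Y).$$

Lemma \ref{rectangle} gives disjoint rectangles $F_i$ that contain the caps, lie inside the digons $U_i$, and have horizontal arcs of length $<19d$ and very short vertical sides. Connect $p$ with the bottom side of $F_i$ as follows. Go along the stem until it nearly reaches the rectangle, and then follow the boundary of the rectangle from the outside. This arc has length $<d+\frac{19}{2}d+O(\epsilon)<11d$. The $k$ arcs form a tree. Let $T$ be a thin disc around this tree that touches each rectangle only along a short piece of its bottom side.

Choose $\delta>0$ so that $F_i([0,1]\times[0,\delta])$ misses $D'_i$. For $s\in[\delta,1]^k$ the set
$$W(s)=T\cup\bigcup_{i=1}^k F_i([0,1]\times[0,s_i])$$
is a disc, and
$$|\partial W(s)|<k\,(2\cdot 11d+2\cdot 19d)=60kd.$$
After rounding the corners, $s\mapsto\partial W(s)$ is a continuous map from the cube to $X$, and $W(s)$ defines its lift to $\tilde X$.

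If $s_i=1$, the core $D'_i$ lies in the interior of $W(s)$. If $s_i=\delta$, it lies outside $W(s)$. So these two faces are mapped to $Y_i$, and the lift agrees with our section on exactly one of them. Hence $w_i$ pulls back to the generator of the first cohomology of the cube modulo this pair of faces. The product of these $k$ generators is the generator of the top cohomology of the cube modulo its boundary. Therefore $H_k(X,Y)\neq 0$, and Lemma \ref{minimax} gives a simple periodic geodesic of index $k$ and length $<60kd$.

\smallskip
\textbf{Case 2.} $b_p\leq 10d$ and $k\leq 3$. Let $B$ be the open ball of a small radius $r$ centered at $p$. A radial diffeomorphism from $\hat M$ to $M\setminus B$ changes the lengths in our contraction of $\partial\hat M$ by $o(1)$ as $r\to 0$. So Lemma \ref{rectangle} applies to $M\setminus B$ with $L=10d+\epsilon$.

Extend the resulting rectangle to a diffeomorphism $S^2\to M$ under which the horizontal arcs are images of arcs of meridians. The remaining parts of the meridians are mapped into $\bar B$. Since $r$ is small, there is a radial $(1+\epsilon)$-Lipschitz diffeomorphism of $M$ that shrinks $\bar B$ by any prescribed factor. Composing with it, we get a diffeomorphism $S^2\to M$ that maps all meridians to curves of length $<11d$.

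It is proven in \cite[\S 2]{LNR2} that if the images of all meridians have length $\leq L$, then the three Lyusternik--Shnirelman classes can be represented by relative cycles of simple curves of length $\leq 4L+\epsilon$. These classes have degrees $1$, $2$ and $3$, and they are non-zero modulo the very short curves. Thus $H_k(X,Y_0)\neq 0$, and Lemma \ref{minimax} with $Y=Y_0$ gives the required geodesic. \qed

\end{document}
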